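\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{slashed}
\usepackage[linktocpage=true]{hyperref}
\allowdisplaybreaks[2]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
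\newtheorem{remark}[theorem]{Remark}

\title[Blow-up for massless Dirac and gauge fields]{Blow-up and failure of peeling for massless Dirac fields coupled to Maxwell and Yang--Mills fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the massless Yang--Mills--Dirac equations on $3+1$ dimensional Minkowski space have smooth, compactly supported Cauchy data which lead to a singularity in finite time. The result holds for every compact gauge group with two Dirac fields in a non-trivial self-conjugate representation, in particular for $SU(2)$ with two doublets. It also holds for the Maxwell--Dirac system with charges $1,1,-1$. For the same systems we find global solutions whose data have the falloff required by conformal compactification, but which grow in time and do not peel. The proofs use conformal images of an explicit static solution, whose spinors are zero modes of the potential generated by their own currents.
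\end{abstract}

\maketitle

\section{Introduction}

The asymptotic behavior of a free massless field on Minkowski space is determined by the falloff of its Cauchy datum. Penrose \cite{Pen} derived the peeling property from Hertz potentials and from conformal compactification, and Christodoulou and Klainerman \cite{CK} proved decay estimates for spins $1$ and $2$. Andersson, B\"ackdahl and Joudioux \cite{ABJ} treated all spins $s$, with data in the weighted Sobolev spaces $H^j_\delta$ of any non-integer weight. They showed that for $j\geq 3$ and $\delta<-2s-1$ the field is $\OO(t^\delta)$ in the interior region, while along outgoing null geodesics its null components peel,
\begin{equation}\label{eq:peeling}
\phi_i=\OO(r^{i-2s-1}),\qquad i=0,\dots,2s .
\end{equation}
This applies in particular to data $\varphi$ with the falloff required by conformal compactification,
\begin{equation}\label{eq:falloff}
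\partial^\ell\varphi=\OO(r^{-2s-2-\ell}),\qquad \ell\geq 0 .
\end{equation}

One wants to know how much of this picture survives when the fields interact. Gauge theory couples the spins $0$, $1/2$ and $1$ in a conformally invariant way. For these systems Choquet-Bruhat and Christodoulou \cite{CBC} used the conformal method to prove global existence and decay for small data. If no spinors are present, smallness is not needed. Eardley and Moncrief \cite{EM} proved global regularity for the Yang--Mills--Higgs equations, and decay for large data is known as well, see Taujanskas \cite{Tau}, Wei, Yang and Yu \cite{WYY} and the references there.

The large data results rest on the positivity of the energy, which is lost for spin $1/2$. The remaining positive conserved quantity is the $L^2$ norm of the spinor, and in three space dimensions this norm is scale invariant. The Cauchy problem for the Maxwell--Dirac equations goes back to Gross \cite{Gro}. Solutions are global in one and two space dimensions \cite{Cha,DS}. In three dimensions one has global existence for small data \cite{Geo,FST} and local existence almost down to the critical regularity \cite{DFS}. As far as we know, global regularity for large data on $\R^{1+3}$ has not been decided for any system of Dirac fields coupled to a Maxwell or Yang--Mills field.

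In this paper we show that it fails. Consider the massless Yang--Mills--Dirac equations in one of the following cases:
\begin{itemize}
\item $G=SU(2)$ with two Dirac doublets;
\item more generally, any compact group $G$ with two Dirac fields in a self-conjugate representation on which the Lie algebra acts non-trivially;
\item $G=SU(2n)$ with $2n$ Dirac fields in the defining representation;
\item $G=U(1)$ with three Dirac fields of charges $1,1,-1$.
\end{itemize}
The main result, Theorem~\ref{th:main}, states that \emph{there are smooth, compactly supported Cauchy data for which the solution blows up in finite time}. It also gives an explicit solution which is real analytic on all of Minkowski space except one point, at which a fixed amount of $L^2$ norm concentrates. The same data lead to blow-up if the spinors acquire a mass from a neutral Higgs field, see Corollary~\ref{cor:higgs}.

The asymptotic estimates fail too, even when the solution is global. Theorem~\ref{th:peeling} gives a global analytic solution with data satisfying \eqref{eq:falloff}, whose spinor is constant and non-zero along an outgoing null geodesic, and whose supremum norm grows at least like $t^2$. Finally, Proposition~\ref{prop:weak} shows that weak solutions in the scale invariant Lebesgue spaces are not unique.

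We explain the method for $G=U(1)$. An inversion takes future timelike infinity to a finite point, and null infinity to the past light cone of that point. It therefore takes a static solution, if this is regular enough at null infinity, to a solution which blows up from smooth data. A static solution consists of potentials $\phi$, $\vec A$ and Weyl spinors $\psi_a$ with
\begin{equation}\label{eq:static}
\begin{gathered}
\sigma\cdot(-i\nabla-\vec A)\psi_a+\phi\psi_a=0,\\
-\Delta\phi=\sum_a\eps_a|\psi_a|^2,\qquad
\curl\curl\vec A=\sum_a\eps_a\,\psi_a^\dagger\vec\sigma\psi_a ,
\end{gathered}
\end{equation}
where $\eps_a=\pm1$ are the charges and the negatively charged fields have been conjugated. We choose potentials which become homogeneous under stereographic projection to $S^3$. Their sources are then polynomials of degree one on $S^3$, up to a conformal factor. Such sources can arise as cross terms between a constant and a linear eigenspinor, if the two belong to the same eigenvalue. A scaling identity fixes the ratio of the electric and magnetic potentials, and it turns out that the required eigenvalue crossing occurs at exactly this ratio. The solution we obtain has $\phi=-6/(1+r^2)$ and three spinors.

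Several ingredients come from earlier work. One of the three spinors, and up to sign the magnetic potential, are those of the zero mode of Loss and Yau \cite{LY}. Further zero modes were found in \cite{AMN}, and Erd\H{o}s and Solovej \cite{ES} analyzed them by passing to $S^3$. Eigenvalue crossings for homogeneous Dirac operators on $S^3$ go back to Hitchin \cite{Hit}. In these constructions the operator is prescribed, whereas here the zero modes must generate the field through Maxwell's equations. The passage from a static solution to a singular one is the relativistic counterpart of the pseudo-conformal blow-up for the critical Schr\"odinger equation \cite{Wei,Mer}, which was carried over to the Chern--Simons--Schr\"odinger system in \cite{Huh}. Standing waves of the massive Maxwell--Dirac equations were constructed in \cite{EGS}, but the mass term excludes this use of them.

Our results do not cover a single Dirac field coupled to a Maxwell field. Proposition~\ref{prop:onesign} shows that the mechanism is absent when all charges have the same sign, and that case remains open. We also do not treat a constant mass term, and we make no claim about the stability of the blow-up.

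\subsection*{Overview of this paper}
Section~\ref{sec:prelim} fixes the equations, reduces them to an abelian system, and introduces a frame adapted to $S^3$. The static solution is constructed in Section~\ref{sec:static}, and its conformal images in Section~\ref{sec:conformal}. The main results are stated and proved in Section~\ref{sec:main}. Appendix~\ref{sec:algebra} contains the computations for the frame.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
The metric is $\ud t^2-\ud x_1^2-\ud x_2^2-\ud x_3^2$, and we write $r=|x|$ and $\Gamma=t^2-r^2$. Repeated indices $\mu,\nu\in\{0,\dots,3\}$ and $k,l\in\{1,2,3\}$ are summed. The Pauli matrices are
\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
and $\sigma_\pm^\mu=(1,\pm\sigma_1,\pm\sigma_2,\pm\sigma_3)$, $\sigma^\mu=\sigma^\mu_+$. Hermitian products are antilinear in the first argument.

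Let $G$ be a compact Lie group with an invariant inner product on its Lie algebra $\mathfrak g$, and let $V_+$, $V_-$ be finite dimensional unitary representations of $G$. The fields are a $\mathfrak g$-valued $1$-form $\bA$ and Weyl spinors $\Psi=(\Psi_+,\Psi_-)$ with values in $\C^2\otimes V_\pm$. With $\bD_\mu=\partial_\mu+\bA_\mu$ and $\bF_{\mu\nu}=[\bD_\mu,\bD_\nu]$, the massless Yang--Mills--Dirac equations are
\begin{equation}\label{eq:YMD}
\sigma_\pm^\mu\bD_\mu\Psi_\pm=0,\qquad \bD^\mu\bF_{\mu\nu}=\bJ_\nu ,
\end{equation}
where
\[
\langle\bJ^\mu,Y\rangle=\sum_\pm\langle\Psi_\pm,-i\sigma_\pm^\mu Y\Psi_\pm\rangle
\quad\text{for all }Y\in\mathfrak g .
\]
These are the Euler--Lagrange equations of the usual Lagrangian
\[
-\tfrac14\langle\bF_{\mu\nu},\bF^{\mu\nu}\rangle+\sum_\pm\re\langle\Psi_\pm,i\sigma^\mu_\pm\bD_\mu\Psi_\pm\rangle .
\]
A Dirac field in a representation $V$ is the case $V_+=V_-=V$. Several Dirac fields correspond to a direct sum.

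\subsection{Analytic framework}
Cauchy data consist of $\bA_k$, $\bF_{0k}$ and $\Psi$ on a time slice, subject to the Gauss constraint $\bD_k\bF_{0k}=\bJ_0$.

\begin{definition}
The data have \emph{conformal falloff} if, for all $\ell\geq0$,
\[
\partial^\ell\Psi=\OO(r^{-3-\ell}),\qquad
\partial^\ell\bF=\OO(r^{-4-\ell}),\qquad
\partial^\ell\bA=\OO(r^{-2-\ell}).
\]
\end{definition}

The first two conditions are \eqref{eq:falloff} for $s=1/2$ and $s=1$. We shall use the following standard fact.

\begin{lemma}\label{lem:uniqueness}
Two smooth solutions of \eqref{eq:YMD} on a truncated cone $\{t_0\leq t\leq t_1,\ r\leq R-(t-t_0)\}$, with the same data on its base, are gauge equivalent.
\end{lemma}

\begin{proof}
Solving an ordinary differential equation in $t$, we put both solutions in the gauge $\bA_0=0$ without changing the data. Then
\begin{gather*}
\partial_t\bA_k=\bF_{0k},\qquad
\partial_t\bF_{0k}=\bD_l\bF_{lk}+\bJ_k,\\
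\partial_t\bF_{kl}=\bD_k\bF_{0l}-\bD_l\bF_{0k},\qquad
\partial_t\Psi_\pm=\mp\sigma_k\bD_k\Psi_\pm .
\end{gather*}
This is a semilinear symmetric hyperbolic system for $(\bA,\bF,\Psi)$ with propagation speeds at most one. The difference of the two solutions satisfies a linear homogeneous system with the same principal part, and vanishes by the energy estimate.
\end{proof}

The same formulation gives local existence for smooth compactly supported data.

\subsection{Reduction to an abelian system}
Throughout the paper we put $(\eps_1,\eps_2,\eps_3)=(1,1,-1)$ and $j^\mu(\psi)=\psi^\dagger\sigma^\mu\psi$. The system we actually solve is
\begin{equation}\label{eq:reduced}
\sigma^\mu(\partial_\mu+iA_\mu)\psi_a=0,\qquad
\partial^\mu F_{\mu\nu}=\sum_{a=1}^3\eps_a\,j_\nu(\psi_a),
\end{equation}
for a real $1$-form $A$, with $F=\ud A$, and three $\C^2$-valued functions $\psi_a$.

\begin{definition}\label{def:admissible}
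The triple $(G,V_+,V_-)$ is \emph{admissible} if there are a non-zero $\Lambda\in\mathfrak g$ and vectors $v_1,v_2\in V_+$, $v_3\in V_-$ such that, for $a=1,2,3$ and all $Y\in\mathfrak g$,
\begin{equation}\label{eq:admissible}
\Lambda v_a=i\eps_av_a,\qquad
\langle v_a,-iYv_a\rangle=\eps_a\langle\Lambda,Y\rangle,\qquad
\langle v_1,Yv_2\rangle=0 .
\end{equation}
\end{definition}

Taking $Y=\Lambda$ shows that $|v_a|=|\Lambda|$ and $v_1\perp v_2$.

\begin{lemma}\label{lem:examples}
Suppose that some non-zero weight $\lambda$ has multiplicity at least two in $V_+$, and that $-\lambda$ is a weight of $V_-$. Then $(G,V_+,V_-)$ is admissible. All the systems listed in the introduction are admissible.
\end{lemma}

\begin{proof}
Regard $\lambda$ as an element of a maximal abelian subalgebra $\mathfrak t$, so that $Yv=i\langle\lambda,Y\rangle v$ for $Y\in\mathfrak t$ and $v$ of weight $\lambda$. The complexification of $\mathfrak t^\perp$ is spanned by root vectors, and these change the weight. Hence
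\[
\langle v,-iYv'\rangle=\langle\lambda,Y\rangle\langle v,v'\rangle
\]
for all $Y\in\mathfrak g$ and all $v,v'$ of weight $\lambda$, and likewise for $-\lambda$. Now take $\Lambda=\lambda/|\lambda|^2$, orthogonal vectors $v_1,v_2$ of weight $\lambda$, and $v_3$ of weight $-\lambda$, all three of length $1/|\lambda|$.

The weights of a self-conjugate representation come in pairs $\pm\lambda$, so this covers two copies of such a representation. It also covers $U(1)$ with charges $1,1,-1$.

For $SU(2n)$ we have $V_\pm=\C^{2n}\otimes\C^{2n}$, with $G$ acting on the first factor. Let $(b_p)$ be the standard basis of $\C^{2n}$, let $\Lambda=i\diag(1_n,-1_n)$, and put
\[
v_1=c\sum_{p=1}^nb_p\otimes b_p,\quad
v_2=c\sum_{p=1}^nb_p\otimes b_{n+p},\quad
v_3=c\sum_{p=1}^nb_{n+p}\otimes b_p .
\]
The first and third conditions in \eqref{eq:admissible} are clear. Since $Y$ is trace free, $\langle v_a,-iYv_a\rangle=-\frac12c^2\eps_a\tr(\Lambda Y)$, which gives the second for a suitable $c>0$.
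\end{proof}

\begin{remark}
Admissibility is preserved when further fields are added. It can also hold for a single Dirac field in an irreducible representation. An example is the $27$ dimensional representation of $SU(3)$, in which the roots are weights of multiplicity two.
\end{remark}

\begin{lemma}\label{lem:embedding}
Let $(G,V_+,V_-)$ be admissible. If $(A,\psi_a)$ solves \eqref{eq:reduced}, then
\begin{equation}\label{eq:embedding}
\bA=A\,\Lambda,\qquad
\Psi_+=\psi_1\otimes v_1+\psi_2\otimes v_2,\qquad
\Psi_-=\sigma_2\bar\psi_3\otimes v_3
\end{equation}
solves \eqref{eq:YMD}, with $\bF=F\Lambda$ and $|\Psi|^2=|\Lambda|^2\sum_a|\psi_a|^2$. The same formulas take data satisfying the Gauss constraint of \eqref{eq:reduced} to data satisfying that of \eqref{eq:YMD}.
\end{lemma}

\begin{proof}
The equation for $\Psi_+$ follows from $\Lambda v_a=iv_a$ for $a=1,2$. Since $\sigma_2\bar\sigma_k\sigma_2=-\sigma_k$, the spinor $\psi^c=\sigma_2\bar\psi_3$ satisfies
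\[
\sigma^\mu_-(\partial_\mu-iA_\mu)\psi^c=0,\qquad
(\psi^c)^\dagger\sigma_-^\mu\psi^c=j^\mu(\psi_3).
\]
The first identity is the equation for $\Psi_-$. The second, together with \eqref{eq:admissible}, gives $\bJ^\mu=\sum_a\eps_aj^\mu(\psi_a)\Lambda$. All commutators vanish, so $\bD^\mu\bF_{\mu\nu}=(\partial^\mu F_{\mu\nu})\Lambda$.
\end{proof}

\subsection{Fundamental operators}
On $\R^3$, with standard basis $e_k$, define
\begin{gather*}
\Omega=\frac2{1+r^2},\qquad U=\frac{1+i\sigma\cdot x}{\sqrt{1+r^2}}\in SU(2),\\
X_0=\Omega-1,\qquad X_k=\Omega x_k,\qquad z=X_0+iX_3,\qquad w=X_1+iX_2 .
\end{gather*}
Then $|z|^2+|w|^2=1$, and $x\mapsto(z,w)$ is the inverse stereographic projection. We also put
\[
n_k=X_0e_k+\Omega x_k\,x+\Omega\,e_k\times x,\qquad
L_k=\Omega^{-1}n_k\cdot\nabla,\qquad L_\pm=L_1\pm iL_2 .
\]

\begin{lemma}\label{lem:frame}
The vectors $n_1,n_2,n_3$ form an oriented orthonormal frame, and the following identities hold, where $\eta$ is any smooth $\C^2$-valued function:
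\begin{gather}
U\sigma_kU^\dagger=\sigma\cdot n_k,\label{eq:frame}\\
-i\sigma\cdot\nabla(\Omega U\eta)=\Omega^2U\bigl(\tfrac32-i\sigma_kL_k\bigr)\eta,\label{eq:dirac}\\
L_3z=iz,\quad L_3w=iw,\quad L_-z=-2\bar w,\quad L_-w=2\bar z,\quad L_+z=L_+w=0,\label{eq:L}\\
\Omega\,n_3\cdot\ud x=\im(\bar z\,\ud z+\bar w\,\ud w),\label{eq:theta}\\
-\Delta\Omega=\Omega^2(1+2X_0),\qquad \curl(\Omega n_3)=2\Omega^2n_3,\label{eq:curl}\\
\curl\curl(\Omega n_3)=2\Omega^2\bigl(-X_2n_1+X_1n_2+2(1+X_0)n_3\bigr).\label{eq:curlcurl}
\end{gather}
\end{lemma}

The proof is given in Appendix~\ref{sec:algebra}.

\section{Construction of a static solution}\label{sec:static}

For time independent fields with $A=\phi\,\ud t-\vec A\cdot\ud x$, the system \eqref{eq:reduced} becomes \eqref{eq:static}.

\subsection{Charges of both signs}
Define
\begin{equation}\label{eq:eta}
\eta_1=\sqrt{\tfrac32}\begin{pmatrix}2\bar z-1\\ iw\end{pmatrix},\qquad
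\eta_2=\sqrt{\tfrac32}\begin{pmatrix}2\bar w\\ -iz\end{pmatrix},\qquad
\eta_3=\sqrt{12}\begin{pmatrix}1\\0\end{pmatrix}.
\end{equation}

\begin{proposition}\label{prop:static}
The fields
\[
\phi=-3\Omega,\qquad \vec A=-\tfrac32\Omega n_3,\qquad \psi_a^{\st}=\Omega U\eta_a
\]
solve \eqref{eq:static}, and $\sum_a\|\psi_a^{\st}\|_{L^2}^2=96\pi^2$.
\end{proposition}

\begin{proof}
We begin with the Weyl equation. Let $\psi=\Omega U\eta$, where $\eta$ has components $(\alpha,\beta)$. By \eqref{eq:frame} and \eqref{eq:dirac},
\[
\sigma\cdot(-i\nabla-\vec A)\psi+\phi\psi
=\Omega^2U\bigl(-i\sigma_kL_k+\tfrac32(\sigma_3-1)\bigr)\eta .
\]
Thus $\psi$ is a zero mode if and only if
\begin{equation}\label{eq:zeromode}
L_3\alpha+L_-\beta=0,\qquad L_+\alpha-L_3\beta=3i\beta .
\end{equation}
The pair $(1,0)$ is a solution. From \eqref{eq:L} and its complex conjugate we get
\begin{align*}
(\alpha,\beta)&=(2\bar z,iw):&
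L_3\alpha+L_-\beta&=-2i\bar z+2i\bar z,&
L_+\alpha-L_3\beta&=-4w+w,\\
(\alpha,\beta)&=(2\bar w,-iz):&
L_3\alpha+L_-\beta&=-2i\bar w+2i\bar w,&
L_+\alpha-L_3\beta&=4z-z .
\end{align*}
Both pairs therefore solve \eqref{eq:zeromode}. Each $\eta_a$ is a linear combination of these three solutions.

We turn to Maxwell's equations. By \eqref{eq:frame}, the current of $\psi=\Omega U\eta$ is
\begin{align*}
|\psi|^2&=\Omega^2\bigl(|\alpha|^2+|\beta|^2\bigr),\\
\psi^\dagger\vec\sigma\psi&=\Omega^2\bigl(2\re(\bar\alpha\beta)\,n_1+2\im(\bar\alpha\beta)\,n_2+(|\alpha|^2-|\beta|^2)\,n_3\bigr).
\end{align*}
For the components $(\alpha_a,\beta_a)$ of \eqref{eq:eta}, the relation $|z|^2+|w|^2=1$ gives
\begin{align*}
\sum_a\eps_a|\alpha_a|^2&=\tfrac32\bigl(|2z-1|^2+4|w|^2-8\bigr)=-\tfrac92-6X_0,\\
\sum_a\eps_a|\beta_a|^2&=\tfrac32\bigl(|w|^2+|z|^2\bigr)=\tfrac32,\\
\sum_a\eps_a\,2\bar\alpha_a\beta_a&=3\bigl(i(2z-1)w-2iwz\bigr)=3X_2-3iX_1 .
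\end{align*}
Hence the total charge density and current are
\[
-3\Omega^2(1+2X_0)\qquad\text{and}\qquad
-3\Omega^2\bigl(-X_2n_1+X_1n_2+2(1+X_0)n_3\bigr).
\]
By \eqref{eq:curl} and \eqref{eq:curlcurl}, these equal $-\Delta\phi$ and $\curl\curl\vec A$.

Finally, $\sum_a|\eta_a|^2=21-6X_0=27-6\Omega$, while $\int\Omega^2\,\ud x=4\pi^2$ and $\int\Omega^3\,\ud x=2\pi^2$. This gives the value of the norm.
\end{proof}

For later use we note that, by \eqref{eq:curl} and \eqref{eq:theta}, the potential and field of this solution satisfy
\begin{gather}
A^{\st}=-3\Omega\,\ud t+\tfrac32\im(\bar z\,\ud z+\bar w\,\ud w),\qquad
F^{\st}\big|_{x=0}=12\,\ud x_1\wedge\ud x_2,\label{eq:Ast}\\
|A^{\st}|\leq C\Omega,\qquad |F^{\st}|\leq C\Omega^{3/2}.\label{eq:Fst}
\end{gather}

\subsection{Charges of one sign}
The next result is not used in the proofs of the main theorems. It explains the choice of the potentials above, and it shows that both signs are needed.

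\begin{proposition}\label{prop:onesign}
Let $G=U(1)$, and consider finitely many Weyl fields $\psi_a$ of either chirality, all with positive charge. Every smooth time independent solution with
\[
\partial^\ell\psi_a=\OO(r^{-3/2-\varepsilon-\ell}),\qquad
\partial^\ell A=\OO(r^{-1-\ell}),\qquad \ell\leq2,
\]
for some $\varepsilon>0$, has $\psi_a=0$ and $F=0$.
\end{proposition}

\begin{proof}
A field of charge $q$ satisfies $H\psi=0$, where $H=\mp i\sigma\cdot\nabla+P$ and $P=q(\phi\mp\sigma\cdot\vec A)$. Applying $x\cdot\nabla$ gives
\[
H(x\cdot\nabla\psi)=-(P+x\cdot\nabla P)\psi .
\]
We take the $L^2$ product with $\psi$, integrate by parts, and sum over the fields. If $\rho$ and $\vec J$ are the total charge density and current, the result is
\[
\int\rho\,(\phi+x\cdot\nabla\phi)\,\ud x=\int\vec J\cdot(\vec A+x\cdot\nabla\vec A)\,\ud x .
\]
Inserting Maxwell's equations and integrating by parts again yields
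\begin{equation}\label{eq:virial}
\int|\nabla\phi|^2\,\ud x=\int|\curl\vec A|^2\,\ud x .
\end{equation}
All boundary terms vanish by the assumed decay. By the formulas of Coulomb and Biot--Savart, \eqref{eq:virial} reads
\[
\iint\frac{\rho(x)\rho(y)-\vec J(x)\cdot\vec J(y)}{|x-y|}\,\ud x\,\ud y=0 .
\]
Since the charges are positive, $|\vec J|\leq\rho$, so the integrand vanishes identically. Thus $\vec J=\rho\,n$ for a fixed unit vector $n$. From $\diverg\vec J=0$ it follows that $\rho$ is constant along the lines parallel to $n$. Hence $\rho=0$, and the claim follows.
\end{proof}

\begin{remark}
The identity \eqref{eq:virial} holds for charges of any sign. For $\phi=f\Omega$ and $\vec A=g\Omega n_3$, with constants $f$ and $g$, it gives $f^2=4g^2$. This is the ratio used in Proposition~\ref{prop:static}.
\end{remark}

\section{Conformal images of the static solution}\label{sec:conformal}

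\subsection{Conformal covariance}
We identify a point of Minkowski space with the Hermitian matrix
\[
Z=t-\sigma\cdot x=\begin{pmatrix}x^-&-\bar y\\-y&x^+\end{pmatrix},
\qquad x^\pm=t\pm x_3,\quad y=x_1+ix_2 .
\]
The metric is then $\det\ud Z$, and $j_\mu(\psi)\,\ud x^\mu=\psi^\dagger\,\ud Z\,\psi$. The adjugate of a $2\times2$ matrix is denoted by $\adj$. The following lemma is the classical conformal invariance of the equations, in the form we need.

\begin{lemma}\label{lem:conformal}
Let $\Phi:Z\mapsto Z'$ be a smooth map on an open subset of Minkowski space. Suppose that there is a smooth invertible matrix function $M$, with real determinant $\kappa$, such that
\begin{equation}\label{eq:M}
\ud Z'=(M^\dagger)^{-1}\,\ud Z\,M^{-1},\qquad
\sigma^\mu\partial_\mu(\kappa^{-1}M^{-1})=0 .
\end{equation}
If $(A',\psi_a')$ solves \eqref{eq:reduced}, then so does
\[
A=\Phi^*A',\qquad \psi_a=\kappa^{-1}M^{-1}(\psi_a'\circ\Phi).
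\]
\end{lemma}

\begin{proof}
For a $1$-form $\omega$ put $\slashed\omega=\sigma^\mu\omega_\mu$, so that $\omega=\frac12\tr(\ud Z\adj\slashed\omega)$. If $\omega=\Phi^*\omega'$, then \eqref{eq:M} gives $\adj\slashed\omega=M^{-1}(\adj\slashed\omega')(M^\dagger)^{-1}$, that is,
\[
\slashed\omega=\kappa^{-2}M^\dagger\slashed\omega'M .
\]
We apply this to $A'$ and to the differentials of the components of $\psi'_a$. Together with the second condition in \eqref{eq:M}, it yields
\[
\sigma^\mu(\partial_\mu+iA_\mu)\psi_a
=\kappa^{-3}M^\dagger\bigl(\sigma^\mu(\partial'_\mu+iA'_\mu)\psi'_a\bigr)\circ\Phi=0 .
\]
Next, $\Phi$ multiplies the metric by $\kappa^{-2}$. By the conformal invariance of the Hodge star on $2$-forms, the $1$-form $\partial^\mu F_{\mu\nu}\,\ud x^\nu$ is $\kappa^{-2}$ times the pullback of the corresponding form for $F'$. The currents transform in the same way, since
\[
\psi_a^\dagger\,\ud Z\,\psi_a=\kappa^{-2}\,\Phi^*(\psi_a'^\dagger\,\ud Z'\,\psi_a').\qedhere
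\]
\end{proof}

We use two such maps. Both have the form
\begin{equation}\label{eq:Phi}
t'=\tau/\kappa,\qquad x'=\xi/\kappa ,
\end{equation}
and are defined where $\kappa\neq0$.

\emph{Case I.} Let $Z'=-Z^{-1}$ and $M=Z$. Then
\begin{equation}\label{eq:caseI}
\kappa=\Gamma,\qquad \tau=-t,\qquad \xi=x,\qquad \adj M=t+\sigma\cdot x .
\end{equation}
The first condition in \eqref{eq:M} is immediate. The second follows from
\[
\kappa^{-1}M^{-1}=-\tfrac12(\partial_t-\sigma\cdot\nabla)\Gamma^{-1},\qquad \Box\,\Gamma^{-1}=0 .
\]

\emph{Case II.} Let
\[
Z'=\frac1{x^-}\begin{pmatrix}-1&-\bar y\\-y&\Gamma\end{pmatrix},\qquad
M=\begin{pmatrix}x^-&-\bar y\\0&1\end{pmatrix}.
\]
Then
\begin{equation}\label{eq:caseII}
\kappa=x^-,\quad \tau=\frac{\Gamma-1}2,\quad
\xi=\Bigl(x_1,x_2,\frac{\Gamma+1}2\Bigr),\quad
\adj M=\begin{pmatrix}1&\bar y\\0&x^-\end{pmatrix}.
\end{equation}
Since $\Gamma/x^-=x^+-|y|^2/x^-$, the first condition in \eqref{eq:M} follows by multiplying out the matrices. The columns of $\kappa^{-1}M^{-1}$ are $((x^-)^{-2},0)$ and $(\bar y(x^-)^{-2},(x^-)^{-1})$. Both are annihilated by
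\[
\sigma^\mu\partial_\mu=\begin{pmatrix}\partial_t+\partial_3&\partial_1-i\partial_2\\ \partial_1+i\partial_2&\partial_t-\partial_3\end{pmatrix},
\]
which is the second condition.

\subsection{Extension across null infinity}
The hypersurface $\kappa=0$ corresponds to the null infinity of the static solution. The transformed fields extend analytically across it.

\begin{proposition}\label{prop:images}
In Case I or Case II, put $N=\kappa^2+|\xi|^2$ and
\[
z=\frac{\kappa^2-|\xi|^2+2i\kappa\xi_3}N,\qquad
w=\frac{2\kappa(\xi_1+i\xi_2)}N ,
\]
and let $\eta_a$ be given by \eqref{eq:eta} with these functions $z,w$. Then
\begin{equation}\label{eq:images}
\begin{aligned}
A&=-6\,\frac{\kappa\,\ud\tau-\tau\,\ud\kappa}N+\frac32\im(\bar z\,\ud z+\bar w\,\ud w),\\
\psi_a&=2N^{-3/2}(\adj M)(\kappa+i\sigma\cdot\xi)\,\eta_a
\end{aligned}
\end{equation}
is a real analytic solution of \eqref{eq:reduced} on $\{N>0\}$. This set is $\R^{1+3}\setminus\{0\}$ in Case I and $\R^{1+3}$ in Case II. On every time slice, the fields have conformal falloff as $r\to\infty$.
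\end{proposition}

\begin{proof}
The fields are clearly analytic where $N>0$. In Case I we have $N=\Gamma^2+r^2$, which vanishes only at the origin. In Case II, $N=0$ would require $x^-=y=0$ and $\Gamma=-1$, but $\Gamma=x^+x^--|y|^2$.

Suppose that $\kappa\neq0$. At the point \eqref{eq:Phi}, the functions $z,w$ of Section~\ref{sec:prelim} take the stated values, and
\[
\Omega=2\kappa^2/N,\qquad
\Omega U=2\operatorname{sgn}(\kappa)\,\kappa^2N^{-3/2}(\kappa+i\sigma\cdot\xi).
\]
By \eqref{eq:Ast} and $\kappa^{-1}M^{-1}=\kappa^{-2}\adj M$, the fields \eqref{eq:images} are those obtained from the static solution by Lemma~\ref{lem:conformal}, except that the spinors are multiplied by $\operatorname{sgn}(\kappa)$. This locally constant sign does not affect \eqref{eq:reduced}. The equations thus hold on the dense set $\kappa\neq0$, and by continuity on all of $\{N>0\}$.

For the falloff, let $t$ be bounded and $r$ large, and put $\hat x^\mu=x^\mu/\Gamma$. Then $\partial^\ell\hat x=\OO(r^{-1-\ell})$ and $\hat x^\mu\hat x_\mu=1/\Gamma$. Each of $\kappa,\tau,\xi_k$ is a linear combination of $1$, $x^\mu$ and $\Gamma$, so that $(\kappa,\tau,\xi)/\Gamma$ is a polynomial in $\hat x$. At $\hat x=0$, the value of $N/\Gamma^2$ is $1$ in Case I and $1/4$ in Case II. Neither $A$ nor $z,w$ change when $(\kappa,\tau,\xi)$ is divided by $\Gamma$. Therefore $A=\hat A_\mu(\hat x)\,\ud\hat x^\mu$ with $\hat A$ analytic near $0$, and
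\[
\partial^\ell A=\OO(r^{-2-\ell}),\qquad \partial^\ell F=\OO(r^{-4-\ell}).
\]
Similarly, $\psi_a$ is the product of $\Gamma^{-2}\adj M$ and an analytic function of $\hat x$. This gives $\partial^\ell\psi_a=\OO(r^{-3-\ell})$.
\end{proof}

\section{Singularities and asymptotic behavior}\label{sec:main}

We can now prove the results announced in the introduction. In this section $(G,V_+,V_-)$ is admissible, and $\Lambda$ is as in Definition~\ref{def:admissible}. We write $\Psi^{\st}$ for the image of the static spinors under \eqref{eq:embedding}, so that $\|\Psi^{\st}\|^2_{L^2}=96\pi^2|\Lambda|^2$.

\subsection{Blow-up in finite time}

\begin{theorem}\label{th:main}
Let $(G,V_+,V_-)$ be admissible.
\begin{enumerate}
\item The equations \eqref{eq:YMD} have a real analytic solution on $\R^{1+3}\setminus\{0\}$, with conformal falloff on every time slice, such that
\[
|\Psi(t,0)|=2\sqrt{15}\,|\Lambda|\,|t|^{-3},\qquad
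|\bF_{12}(t,0)|=12\,|\Lambda|\,t^{-4},
\]
and
\begin{equation}\label{eq:bubble}
\Psi(t,x)-t^{-3}\Psi^{\st}(x/t^2)\longrightarrow\Psi(0,x)
\quad\text{in }L^2(\R^3)\text{ as }t\to0 .
\end{equation}
\item There are smooth, compactly supported Cauchy data on $\{t=-1\}$, satisfying the Gauss constraint, for which \eqref{eq:YMD} has no smooth solution on $[-1,0]\times\R^3$, in any gauge.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:embedding}, we may construct the solution and the data for \eqref{eq:reduced}. We use Case I of Proposition~\ref{prop:images}, where
\begin{equation}\label{eq:blowup}
\psi_a=2N^{-3/2}(t+\sigma\cdot x)(\Gamma+i\sigma\cdot x)\,\eta_a,\qquad N=\Gamma^2+r^2 .
\end{equation}

(1) On the axis $x=0$ we have $(z,w)=(1,0)$. Hence $\psi_a=2t^{-3}\eta_a$ and $\sum_a|\eta_a|^2=15$ there. On the axis we also have $x'=0$ and $\ud x'_k=t^{-2}\ud x_k$, so \eqref{eq:Ast} gives $F_{12}=12\,t^{-4}$.

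For $|t|\leq1$ there is a constant $c>0$ such that
\begin{equation}\label{eq:N}
N\geq c\,(t^4+r^2+r^4).
\end{equation}
Indeed, for $r\leq2$ this follows from $t^4\leq2\Gamma^2+2r^4$, and for $r\geq2$ from $|\Gamma|\geq\frac34r^2$. Write $\psi_a=\psi_a^{(1)}+\psi_a^{(2)}$, according to the two terms of the factor $t+\sigma\cdot x$ in \eqref{eq:blowup}. The matrix $N^{-1/2}(\Gamma+i\sigma\cdot x)$ is unitary and $\eta_a$ is bounded, so
\begin{equation}\label{eq:psibounds}
|\psi_a^{(1)}|\leq\frac{C|t|}{t^4+r^2},\qquad
|\psi_a^{(2)}|\leq\frac C{r+r^3}.
\end{equation}
By dominated convergence, $\psi_a^{(2)}(t,\cdot)\to\psi_a(0,\cdot)$ in $L^2$. For fixed $x$, the rescaled function $t^3\psi_a^{(1)}(t,t^2x)$ tends to $\psi_a^{\st}(x)$, and it is bounded by $C/(1+r^2)$. It therefore converges in $L^2$. Since this rescaling preserves the $L^2$ norm, \eqref{eq:bubble} follows.

(2) Let $(A_k,E_k,\psi_a)$, with $E_k=F_{0k}$, be the data of the solution above at $t=-1$. Choose a real function $\chi\in C_0^\infty(\{r<3\})$ with $\chi=1$ for $r\leq2$. The error in the constraint caused by cutting off is
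\[
b=\diverg(\chi E)-\chi^2\sum_a\eps_a|\psi_a|^2 ,
\]
and it is supported in $\{2\leq r\leq3\}$. Choose a constant $K>\sup|b|$ and a real function $\chi'\in C_0^\infty(\{1<r<4\})$ with $\chi'=1$ for $2\leq r\leq3$.

For $r>1$, both matrices in \eqref{eq:blowup} are invertible, and $\eta_2,\eta_3$ have no zeros. Thus, for $a=2,3$, the spinor $\psi_a^\perp=\sigma_2\bar\psi_a/|\psi_a|$ is smooth for $r>1$. It has length one and is orthogonal to $\psi_a$. Define
\begin{gather*}
\tilde A_k=\chi A_k,\qquad \tilde E_k=\chi E_k,\qquad \tilde\psi_1=\chi\psi_1,\\
\tilde\psi_2=\chi\psi_2+\chi'\sqrt{K+b}\;\psi_2^\perp,\qquad
\tilde\psi_3=\chi\psi_3+\chi'\sqrt K\;\psi_3^\perp .
\end{gather*}
These data are smooth and compactly supported, and they agree with the original ones for $r\leq1$. They satisfy the constraint, since
\[
\sum_a\eps_a|\tilde\psi_a|^2=\chi^2\sum_a\eps_a|\psi_a|^2+\chi'^2b=\diverg\tilde E .
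\]

Suppose that the corresponding data for \eqref{eq:YMD} had a smooth solution on $[-1,0]\times\R^3$. By Lemma~\ref{lem:uniqueness}, it would be gauge equivalent to the solution of part (1) on $\{-1\leq t\leq t_1,\ r\leq-t\}$, for every $t_1<0$. The gauge invariant function $|\Psi|$ would then be unbounded near the origin, a contradiction.
\end{proof}

The bosonic theories of \cite{EM} include scalar fields, so it is natural to add one. For Dirac fields, $V_+=V_-$, consider the system with a real scalar $h$,
\begin{equation}\label{eq:higgs}
\begin{gathered}
\sigma^\mu_\pm\bD_\mu\Psi_\pm=-ih\Psi_\mp,\qquad \bD^\mu\bF_{\mu\nu}=\bJ_\nu,\\
\Box h+h(h^2-m^2)=-2\re\langle\Psi_+,\Psi_-\rangle .
\end{gathered}
\end{equation}
In the vacuum $h=m$, the Dirac fields have mass $m$.

\begin{corollary}\label{cor:higgs}
Let $(G,V,V)$ be admissible and $m\geq0$. There are smooth data for \eqref{eq:higgs}, equal to the vacuum outside a ball, which have no global smooth solution.
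\end{corollary}

\begin{proof}
The vector $v_3$ is orthogonal to $v_1$ and $v_2$, since it belongs to a different eigenvalue of $\Lambda$. Hence $\langle\Psi_+,\Psi_-\rangle=0$ in \eqref{eq:embedding}, and the solution of Theorem~\ref{th:main}(1), together with $h=0$, solves \eqref{eq:higgs}. Take the data of Theorem~\ref{th:main}(2), with $\partial_th=0$ and with $h$ equal to $0$ for $r\leq1$ and to $m$ for $r\geq2$. Lemma~\ref{lem:uniqueness} remains valid, with $h$ and $\partial_\mu h$ as additional unknowns, and we conclude as before.
\end{proof}

\subsection{Failure of decay and peeling}
In Case II the singular point lies on null infinity.

\begin{theorem}\label{th:peeling}
Let $(G,V_+,V_-)$ be admissible. The equations \eqref{eq:YMD} have a real analytic solution on all of $\R^{1+3}$, with conformal falloff on every time slice, such that
\begin{enumerate}
\item $|\Psi|$ is a positive constant along the outgoing null geodesic $x=(0,0,t)$, $t\geq0$;
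\item for some $c>0$ and all $t\geq0$,
\[
\|\Psi(t)\|_{L^\infty}\geq c\,t^2,\qquad \|\bF(t)\|_{L^\infty}\geq c\,t^2 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We use Case II of Proposition~\ref{prop:images}. On the geodesic we have $x^-=y=\Gamma=0$. By \eqref{eq:caseII},
\[
\kappa=0,\quad \xi=(0,0,\tfrac12),\quad N=\tfrac14,\quad (z,w)=(-1,0),\quad \adj M=\diag(1,0).
\]
All three spinors are therefore constant there, and $\psi_3=8i\eta_3\neq0$. This proves (1).

Now consider the curve $x=(0,0,\sqrt{1+t^2})$. On it, $y=0$ and $\Gamma=-1$, so that
\[
\xi=0,\qquad N=(x^-)^2,\qquad \adj M=\diag(1,x^-).
\]
Hence $|\psi_3|=2\sqrt{12}\,(x^-)^{-2}$. Moreover $x'=0$, and $\ud x_k'=\ud x_k/x^-$ for $k=1,2$, so \eqref{eq:Ast} gives $F_{12}=12\,(x^-)^{-2}$. Since $|x^-|^{-1}=t+\sqrt{1+t^2}\geq2t$, this proves (2).
\end{proof}

\begin{remark}
The spinors of these data belong to $H^j_\delta$ for all $j$ and all $\delta>-3$, and the curvature does so for all $\delta>-4$. Free fields with data in these spaces satisfy \eqref{eq:peeling}, by \cite{ABJ}. In particular, their spinor is $\OO(r^{-1})$ along outgoing null geodesics, in contrast with (1).
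\end{remark}

\subsection{Weak solutions}
The norms of $\Psi$ in $L^2$, of $\bA$ in $L^3$ and of $\bF$ in $L^{3/2}$ are scale invariant. If they are bounded in time, all terms in \eqref{eq:YMD} and in the definition of $\bF$ make sense as distributions. In this class the trivial solution is not unique.

\begin{proposition}\label{prop:weak}
Let $(G,V_+,V_-)$ be admissible. There is a non-zero distributional solution of \eqref{eq:YMD} on $\{t<1\}$ which is supported in $\{r\leq t\}$ and satisfies
\[
\sup_{t<1}\bigl(\|\Psi(t)\|_{L^2}+\|\bA(t)\|_{L^3}+\|\bF(t)\|_{L^{3/2}}\bigr)<\infty .
\]
\end{proposition}

\begin{proof}
Multiply the fields $A,F,\psi_a$ of Case I by the characteristic function of $\{r<t\}$. We first check that this creates no singular terms on the cone $r=t>0$. Near the cone, $N=r^2+\Gamma^2$, $z=-1+\OO(\Gamma)$, and \eqref{eq:images} gives
\[
A=-6\,r^{-2}(t\,\ud\Gamma-\Gamma\,\ud t)-3\,\ud(\Gamma x_3/N)+\Gamma^2\omega
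\]
with a smooth $1$-form $\omega$. On the cone, $A$ is therefore a multiple of $\ud\Gamma$, and
\[
F=-12\,r^{-3}(r\,\ud t-t\,\ud r)\wedge\ud\Gamma=0 .
\]
Moreover $(\sigma^\mu\partial_\mu\Gamma)\psi_a=2(t-\sigma\cdot x)\psi_a$ vanishes on the cone, by \eqref{eq:blowup}. Thus the truncated fields satisfy $F=\ud A$ and \eqref{eq:reduced} in the sense of distributions for $t>0$.

For $r<t<1$ we have $0<\Gamma\leq t^2$, and \eqref{eq:Phi} gives
\[
|\ud x'^\mu|\leq Ct^2\Gamma^{-2},\qquad
|\ud x'^\mu\wedge\ud x'^\nu|\leq Ct^2\Gamma^{-3}.
\]
Combining this with \eqref{eq:Fst}, $\Omega=2\Gamma^2/N$, \eqref{eq:blowup} and \eqref{eq:N}, we obtain
\[
|\psi_a|\leq\frac{Ct}{t^4+r^2},\qquad
|A|\leq\frac{Ct^2}{t^4+r^2},\qquad
|F|\leq\frac{Ct^2}{(t^4+r^2)^{3/2}} .
\]
The three norms are therefore bounded. Since the supports shrink to a point, H\"older's inequality shows that the $L^1$ norms of $\psi_a$, $A$ and $F$ tend to zero as $t\downarrow0$. Hence no boundary terms arise at $t=0$, and the equations hold on all of $\{t<1\}$. The computation of Lemma~\ref{lem:embedding} now gives the solution of \eqref{eq:YMD}.
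\end{proof}

\appendix

\section{Algebraic properties of the frame}\label{sec:algebra}

\begin{proof}[Proof of Lemma~\ref{lem:frame}]
We use $\nabla\Omega=-\Omega^2x$, $\Omega r^2=2-\Omega$, and
\[
(\sigma\cdot p)(\sigma\cdot q)=p\cdot q+i\sigma\cdot(p\times q)
\]
for $p,q\in\R^3$. The last identity gives
\[
(1+i\sigma\cdot x)\,\sigma_k\,(1-i\sigma\cdot x)
=\sigma\cdot\bigl((1-r^2)e_k+2x_kx+2e_k\times x\bigr),
\]
which is \eqref{eq:frame}. Conjugation by $U\in SU(2)$ induces a rotation, so the $n_k$ form an oriented orthonormal frame. From the definition we have $n_k\cdot x=x_k$, that is, $x=x_kn_k$.

Since $\Omega U=2(1+r^2)^{-3/2}(1+i\sigma\cdot x)$, we get
\[
-i\sigma\cdot\nabla(\Omega U)
=6(1+r^2)^{-5/2}\bigl(1+r^2+i\sigma\cdot x\,(1+i\sigma\cdot x)\bigr)
=\tfrac32\Omega^2U .
\]
By \eqref{eq:frame}, $\sigma_lU\partial_l\eta=U\sigma_k(n_k\cdot\nabla)\eta$. These two identities prove \eqref{eq:dirac}.

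Next,
\[
L_kX_0=-X_k,\qquad
L_kX_l=n_k\cdot e_l-\Omega x_kx_l=X_0\delta_{kl}+\Omega\,(e_k\times x)\cdot e_l .
\]
It follows that
\begin{align*}
L_1z&=-\bar w,& L_2z&=-i\bar w,& L_3z&=iz,\\
L_1w&=\bar z,& L_2w&=i\bar z,& L_3w&=iw,
\end{align*}
which is \eqref{eq:L}. The form $\bar z\,\ud z+\bar w\,\ud w$ thus takes the values $0,0,i$ on $L_1,L_2,L_3$, and this proves \eqref{eq:theta}.

For the Laplacian we have
\[
-\Delta\Omega=\diverg(\Omega^2x)=3\Omega^2-2\Omega^3r^2=\Omega^2(2\Omega-1)=\Omega^2(1+2X_0).
\]
For the curl, write $\Omega n_3=\frac12\Omega^2W$ with $W=(1-r^2)e_3+2x_3x+2e_3\times x$. Then
\[
\curl W=4(e_3+e_3\times x),\qquad
x\times W=-(1-r^2)\,e_3\times x+2r^2e_3-2x_3x ,
\]
and so
\[
\curl(\Omega n_3)=\Omega^3\bigl((1+r^2)(e_3+e_3\times x)-x\times W\bigr)=\Omega^3W=2\Omega^2n_3 .
\]
This completes \eqref{eq:curl}. Finally, $x=x_kn_k$ gives $\Omega\,x\times n_3=X_2n_1-X_1n_2$. Hence
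\[
\curl(\Omega^2n_3)=\nabla\Omega\times\Omega n_3+2\Omega^3n_3
=\Omega^2\bigl(-X_2n_1+X_1n_2+2\Omega n_3\bigr),
\]
and \eqref{eq:curlcurl} follows.
\end{proof}

\end{document}
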